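\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{remark}{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fk}{\mathfrak k}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fv}{\mathfrak v}
\newcommand{\fn}{\bar{\mathfrak n}}
\newcommand{\F}{\mathcal F}
\newcommand{\E}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cP}{\mathcal P}
\newcommand{\Z}{\mathcal Z}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[1]{\langle #1\rangle}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Uniform estimates for spherical functions]{Uniform estimates for spherical functions on symmetric spaces of arbitrary rank}
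\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a real semisimple Lie group with maximal compact subgroup $K$, and let $\varphi_\lambda$ be the spherical function on $G/K$ with real spectral parameter $\lambda$. We bound $\varphi_\lambda(e^H)$ by a sum over the Weyl group of products of rank one majorants. The bound is uniform in $\lambda$ and $H$, neither of which has to be regular or bounded. We prove the corresponding estimates on flat and on compact symmetric spaces, and show that the flat majorant is optimal for the underlying oscillatory integrals. The critical set of the phase degenerates along the walls in both variables. We treat it by a partial desingularization, together with integration by parts along one vector field that is gradient-like for all values of the parameters.
\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a connected, non-compact real semisimple Lie group with finite center, $\fg=\fk\oplus\fp$ a Cartan decomposition of its Lie algebra, and $G=KAN$ an Iwasawa decomposition, so that $g\in\kappa(g)e^{\cH(g)}N$ with $\kappa(g)\in K$ and $\cH(g)\in\fa$. We identify $\fa$ with its dual by the Killing form. Let $\Sigma$ be the set of restricted roots, $m_\alpha$ their multiplicities, $\Sigma^+$ and $\Sigma_0^+$ the positive and the indivisible positive roots, $W$ the Weyl group, and $\rho=\frac12\sum_{\alpha\in\Sigma^+}m_\alpha\alpha$. Elements of the closure of the positive chamber $\fa^+$ are called dominant. The spherical functions that occur in the Plancherel formula of $G/K$ are
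\begin{equation}\label{eq:phi}
\varphi_\lambda(g)=\int_K e^{\ip{i\lambda-\rho,\cH(gk)}}\,dk,\qquad \lambda\in\fa,
\end{equation}
and they are determined by their values at the points $e^H$ with $H$ dominant. Their analogues on the flat space $\fp$, the generalized Bessel functions, are the case $a=1$ of the integrals
\begin{equation}\label{eq:I}
I(H,\lambda;a)=\int_K e^{i\ip{\Ad(k)\lambda,H}}a(k)\,dk,\qquad a\in C^\infty(K).
\end{equation}
On the simply connected compact dual $U/K$ one has the zonal spherical functions $\phi_\mu$, indexed by the highest weights $\mu$ of the spherical representations and normalized by $\phi_\mu(e)=1$.

Our aim is to estimate these functions uniformly in both variables. Bounds of this kind are the analytic input for $L^p$ and sup-norm estimates of automorphic forms, and for remainder estimates in the trace formula \cite{marshall,blomer-pohl,matz-templier}. The obstacle lies in the critical set. The phase in \eqref{eq:I} is stationary where $[\Ad(k)\lambda,H]=0$, and its Hessian at $w\in W$ has eigenvalues proportional to the products $\alpha(H)\alpha(w\lambda)$. When $H$ and $\lambda$ approach the walls, possibly at many different rates, these eigenvalues collapse and the dimension of the critical set jumps. The total critical set in $K\times\fa\times\fa$ is therefore singular.

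Cassanas and Ramacher \cite{cassanas-ramacher} met a singularity of this nature in their work on reduced Weyl asymptotics. Their phase is $\ip{x-kx,\xi}$, which for $K$ acting on $\fp$ agrees with ours up to a sign and a term independent of $k$. They blow up the variable $\xi$, write the phase as an exceptional coordinate times a function with clean critical set, and absorb that coordinate into the asymptotic parameter. We start from this idea. In a chart of an iterated blow-up of the spectral parameter every root becomes a monomial times a unit, and each root direction receives an asymptotic parameter of its own. The phase is now a sum of several clean pieces with different monomial coefficients. We rule out cancellation between them by showing that they all increase along one fixed vector field.

The main result is Theorem \ref{thm:main}. It states that for all dominant $H$ and all $\lambda\in\fa$
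\[
|\varphi_\lambda(e^H)|\le C\,e^{-\rho(H)}\,\Theta(H,\lambda),
\]
where $C$ depends only on $G$, and
\begin{equation}\label{eq:Theta}
\Theta(H,\lambda)=\sum_{w\in W}\ \prod_{\alpha\in\Sigma_0^+}
\frac{1+\min\big(\alpha(H),|\alpha(w\lambda)|^{-1}\big)}
{\big(1+\min(\alpha(H),1)\,|\alpha(w\lambda)|\big)^{(m_\alpha+m_{2\alpha})/2}} .
\end{equation}
For bounded $H$ this is comparable to
\begin{equation}\label{eq:Omega}
\Omega(H,\lambda)=\sum_{w\in W}\ \prod_{\alpha\in\Sigma^+}\big(1+|\alpha(H)\,\alpha(w\lambda)|\big)^{-m_\alpha/2}.
\end{equation}
Theorem \ref{thm:flat} shows that $\Omega(H,\lambda)$ is the exact order of magnitude of the functional $a\mapsto I(H,\lambda;a)$ on all of $\fa\times\fa$. Theorem \ref{thm:compact} gives the corresponding upper bound on the whole of $U/K$, with $\sin\alpha(H)$ in place of $\alpha(H)$.

The behavior of $\varphi_\lambda(e^H)$ for fixed $\lambda$ and large $H$ was described by Harish-Chandra \cite{harish-chandra}, and the exact size of $\varphi_0$ by Anker \cite{anker}. The study of large $\lambda$ by stationary phase is due to Duistermaat, Kolk and Varadarajan \cite{dkv}. Their estimates are uniform in $\lambda$ when $H$ ranges over a compact set of elements with a fixed centralizer. For compact spaces see Clerc \cite{clerc}. Marshall \cite{marshall} obtained the majorant $\Omega$ for bounded $H$ when the direction of $\lambda$ stays away from the walls, and its analogue near the origin of $U/K$. He left open the removal of this regularity assumption. Without it, Blomer and Pohl \cite{blomer-pohl} and Matz and Templier \cite{matz-templier} proved bounds of the form $(1+|\lambda||H|)^{-1/2}$, and Li \cite{li} obtained $\Omega$ for $\mathrm{SL}(3,\R)$ and bounded $H$. The closest global result known to us is that of Brumley, Marshall, Matz and Peterson \cite{bmmp}, which gives the dependence on large $H$ uniformly across the walls, but loses a power of $1+|\lambda|$. For complex groups explicit formulas are available, and uniform estimates have been derived from them \cite{cowling-nevo,bmmp}. To our knowledge, the case of a general real group was open even for bounded $H$.

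Several of our tools are classical. The flows of $A$ on flag manifolds, their linearization, and their relation to the phase functions are studied in \cite{dkv}. The descent to Levi subgroups through the constant term is Harish-Chandra's, and the device of moving $\lambda$ off the poles of the $c$-function is a known one; compare \cite{bmmp}. The new points are the use of a single flow for all parameters (Proposition \ref{prop:phase}), and a comparison with the constant term that loses nothing in $\lambda$ (Proposition \ref{prop:ct}). Only real spectral parameters are considered.

\section{Spherical functions and their constant terms}

We first fix the notation and collect the known results that will be used. Since spherical functions depend only on $\fg$, we may suppose that $G$ lies in the simply connected group $G_\C$. Then $U\subset G_\C$ is the subgroup with Lie algebra $\fk\oplus i\fp$. On $\fg$ we use the inner product given by the Killing form and the Cartan involution. Let $M$ be the centralizer of $A$ in $K$, and $n=\dim K/M$. Elements of $W$ are identified with fixed representatives in $K$. Let $\omega_1,\dots,\omega_r\in\fa$ be the basis dual to the simple roots. We always write
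\[
\lambda=\sum_l s_l\,\omega_l,\qquad H=\sum_j t_j\,\omega_j,\qquad \hat H=\sum_j\min(t_j,1)\,\omega_j ,
\]
so that dominance means $s_l\ge0$, respectively $t_j\geq0$. The constants implied by $\lesssim$, $\asymp$ and $O(\cdot)$ may depend on $G$ and on fixed radii, cut-off functions and orders of differentiation, but never on $H$ or $\lambda$. For dominant $H$ and $\alpha\in\Sigma^+$ one has
\begin{equation}\label{eq:hat}
\min(\alpha(H),1)\le\alpha(\hat H)\lesssim\min(\alpha(H),1),\qquad\text{and hence}\qquad \Omega(\hat H,\lambda)\lesssim\Theta(H,\lambda).
\end{equation}

By a Levi subgroup we mean the centralizer $L$ in $G$ of a subset of the $\omega_j$. Its roots, Weyl group and half sum of positive roots are denoted by $\Sigma_L$, $W_L$ and $\rho_L$, and we put $K_L=K\cap L$. The vector $\rho-\rho_L$ is orthogonal to $\Sigma_L$. For any $\nu\in\fa$ orthogonal to $\Sigma_L$,
\begin{equation}\label{eq:hom}
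\ip{\nu,\cH(gg')}=\ip{\nu,\cH(g)}+\ip{\nu,\cH(g')},\qquad g\in G,\ g'\in L,
\end{equation}
and the last term vanishes if $g'$ is unipotent or lies in $K_L$. Define $\varphi^L_\lambda$ by \eqref{eq:phi} with $K_L,\rho_L$ in place of $K,\rho$. On $A$, this function is a unitary character times a spherical function of the semisimple part of $L$. Finally, put $\Phi_\lambda(H)=e^{\rho(H)}\varphi_\lambda(e^H)$.

\begin{theorem}[Harish-Chandra, Gindikin--Karpelevich]\label{thm:HC}\
\begin{enumerate}
\item[(i)] $\varphi_\lambda(e^H)$ is $W$-invariant in $\lambda$ and in $H$. There is an integer $n_0$ such that $\Phi_0(H)\lesssim(1+|H|)^{n_0}$ for dominant $H$, and likewise for every Levi subgroup.
\item[(ii)] Let $L$ be the centralizer of $\omega_j$, and $c^L$ the quotient of the $c$-functions of $G$ and $L$. Then $c^L$ is $W_L$-invariant, and for regular $\lambda\in\fa$
\begin{equation}\label{eq:c}
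|c^L(\lambda)|\asymp\prod_{\alpha\in\Sigma_0^+\setminus\Sigma_L}\frac{1+|\alpha(\lambda)|^{-1}}{(1+|\alpha(\lambda)|)^{(m_\alpha+m_{2\alpha})/2}} .
\end{equation}
For such $\lambda$, define the constant term
\begin{equation}\label{eq:ct}
\Phi^j_\lambda(H)=\sum_{w\in W_L\backslash W}c^L(w\lambda)\,e^{\rho_L(H)}\varphi^L_{w\lambda}(e^H).
\end{equation}
Then $(\Phi_\lambda-\Phi_\lambda^j)(H+\tau\omega_j)\to0$ as $\tau\to+\infty$, for each fixed $H\in\fa^+$.
\end{enumerate}
\end{theorem}

\begin{proof}
See \cite{gangolli-varadarajan}, Chapters 4 and 5, and \cite{helgason}, Chapter IV. The function \eqref{eq:ct} is the sum of those terms of the Harish-Chandra series of $\Phi_\lambda$ that do not decay in the direction $\omega_j$.
\end{proof}

Let $\E_d$ be the set of all functions $\gamma(\tau)=\sum_{m=1}^d a_me^{i\xi_m\tau}$ with $a_m\in\C$ and $\xi_m\in\R$. Note that $\tau\mapsto\Phi^j_\lambda(H+\tau\omega_j)$ belongs to $\E_{|W|}$.

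\begin{theorem}[Tur\'an's lemma]\label{thm:turan}
There is an absolute constant $C$ such that for all $\gamma\in\E_d$ and all bounded intervals $I'\subset I$ one has $\sup_I|\gamma|\le(C|I|/|I'|)^{d-1}\sup_{I'}|\gamma|$.
\end{theorem}

\begin{proof}
See \cite{nazarov}.
\end{proof}

We also need the standard approximate differential equation for matrix coefficients. For $\nu\in\fa$, let $\pi_\nu$ be the unitary principal series representation of a Levi subgroup $L$ on $L^2(K_L/M)$, given by
\[
(\pi_\nu(g^{-1})v)(k)=e^{\ip{i\nu-\rho_L,\cH(gk)}}\,v(\kappa(gk)).
\]
Fix $w\in W$. For dominant $H$ and $v,v'\in C^\infty(K_L/M)$, put $Y=w^{-1}H$ and
\[
B_\nu(H;v,v')=\exp\Big(\frac12\sum_{\alpha\in\Sigma_L^+}m_\alpha|\alpha(Y)|\Big)\,\big(\pi_\nu(e^{-Y})v,v'\big)_{L^2}.
\]

\begin{lemma}\label{lem:ode}
For every $m\ge0$,
\[
|\partial_{t_j}^mB_\nu(H;v,v')|\lesssim(1+|H|)^{n_0}(1+|\nu|)^m\|v\|_{C^m}\|v'\|_{C^0}.
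\]
Moreover, there are an integer $m_0$ and monic polynomials $\cP_\nu$ of degree at most $m_0$, independent of $H,v,v'$, such that
\[
|\cP_\nu(\partial_{t_j})B_\nu(H;v,v')|\lesssim e^{-t_j}(1+|H|)^{n_0}(1+|\nu|)^{m_0}\|v\|_{C^{m_0}}\|v'\|_{C^{m_0}}.
\]
The zeros of $\cP_\nu$ are $O(1+|\nu|)$, and their real parts lie in a finite set independent of $\nu$.
\end{lemma}

\begin{proof}
We have $|(\pi_\nu(e^{-Y})v,v')|\le\varphi_0^L(e^Y)\|v\|_{C^0}\|v'\|_{C^0}$, so the case $m=0$ follows from Theorem \ref{thm:HC}(i). Put $Y_0=w^{-1}\omega_j$. Each $|\alpha(Y)|$ is linear in $H$ on the closed chamber. Hence $\partial_{t_j}$ has the effect of replacing $v$ by $(c_1-\pi_\nu(Y_0))v$, with a real constant $c_1$. For $X\in\fl$, the operator $\pi_\nu(X)$ is of first order with coefficients $O(1+|\nu|)$. This proves the first assertion.

For the second we follow \cite{casselman-osborne}; the facts used are in \cite{knapp}, Chapter VIII. Decompose $\fl=\fl_-\oplus\fl_0\oplus\fl_+$ according to the sign of $\ad Y_0$, and let $\mathfrak h\supset\fa$ be a Cartan subalgebra of $\fl_\C$. Every central element $z$ of $\mathcal U(\fl)$ is congruent modulo $\fl_+\mathcal U(\fl)$ to a central element of $\mathcal U(\fl_0)$. The images of these two elements under the Harish-Chandra isomorphisms differ by the shift by $\frac12\tr\ad|_{\fl_+}$. Let $z_m$ be the central elements of $\mathcal U(\fl)$ whose images are the coefficients of $\zeta^m$ in $\prod_\sigma(\zeta-\sigma Y_0)$, where $\sigma$ runs over the Weyl group of $(\fl_\C,\mathfrak h)$. This polynomial vanishes at $\zeta=Y_0$, so for some real constant $c_2$
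\[
\sum_m z_m(Y_0+c_2)^m\in\fl_+\,\mathcal U(\fl).
\]
The representation $\pi_\nu$ has infinitesimal character $\Lambda=-i\nu+\rho_{\mathfrak m}$, where $\rho_{\mathfrak m}$ is the half sum of positive roots of $M$. The above element therefore acts as $\prod_\sigma(\pi_\nu(Y_0)+c_2-\Lambda(\sigma Y_0))$, and the real part of $\Lambda(\sigma Y_0)$ does not depend on $\nu$. Substituting $c_1-\partial_{t_j}$ for $\pi_\nu(Y_0)$ gives $\pm\cP_\nu(\partial_{t_j})$.

Consequently, $\cP_\nu(\partial_{t_j})B_\nu$ is a finite sum of terms
\[
B_\nu(H;\pi_\nu(XD)v,v')=-e^{-\beta(Y)}B_\nu(H;\pi_\nu(D)v,\pi_\nu(X)v')
\]
with fixed $D\in\mathcal U(\fl)$ and $X\in\fg_\beta\subset\fl_+$. Since $(w\beta)(\omega_j)>0$, we have $\beta(Y)=(w\beta)(H)\ge t_j$. The case $m=0$ now gives the estimate.
\end{proof}

\section{Flows on the flag manifold and the method of stationary phase}

In this section we introduce the vector field along which we shall integrate by parts. Let $P=MAN$ and $\F=G/P=K/M$, with the $K$-invariant probability measure $dx$. For $x=kM$ put $x\lambda=\Ad(k)\lambda$, and define
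\[
\psi_{\lambda,H}(x)=\ip{x\lambda,H},\qquad \Psi_{\lambda,H}(x)=\ip{\lambda,\cH(e^Hk)},\qquad \delta_H=e^{-\Psi_{\rho,H}}.
\]
Thus $\varphi_\lambda(e^H)=\int_\F e^{i\Psi_{\lambda,H}}\delta_H\,dx$. For any $g\in G$ one has $\Psi_{\lambda,H}(gP)=\ip{\lambda,\cH(e^Hg)-\cH(g)}$, and therefore
\begin{equation}\label{eq:cocycle}
\Psi_{\lambda,H+H'}(x)=\Psi_{\lambda,H'}(e^Hx)+\Psi_{\lambda,H}(x).
\end{equation}

Let $Y\in\fa$, and decompose $Y'=\Ad(k^{-1})Y$ into its root components $Y'_\alpha$. Its Iwasawa components in $\fk$ and $\fa$ are $\sum_{\alpha>0}(Y'_{-\alpha}-Y'_\alpha)$ and $Y'_0$. It follows that, for dominant $\lambda$,
\begin{equation}\label{eq:flow}
\frac d{d\tau}\Big|_{\tau=0}\Psi_{\lambda,\tau Y}(x)=\psi_{\lambda,Y}(x),\qquad
\frac d{d\tau}\Big|_{\tau=0}(e^{\tau Y}x)\lambda=|\ad(x\lambda)|\,Y,
\end{equation}
where $|\ad X|$ is the absolute value of the symmetric operator $\ad X$, $X\in\fp$. Indeed, the second derivative equals $\Ad(k)\sum_{\alpha>0}\alpha(\lambda)(Y'_\alpha+Y'_{-\alpha})$. From \eqref{eq:cocycle} and \eqref{eq:flow} we get
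\begin{equation}\label{eq:average}
\Psi_{\lambda,H}(x)=\int_0^1\psi_{\lambda,H}(e^{\tau H}x)\,d\tau,
\end{equation}
which by linearity holds for all $\lambda$. We now split the phase into pieces that do not depend on the parameters. Put
\begin{align*}
f_{lj}(x)&=\ip{x\omega_l,\omega_j}, & \psi_{\lambda,H}&=\sum_{l,j}s_lt_j\,f_{lj},\\
q_{lj}(x)&=\big|[x\omega_l,\omega_j]\big|^2, & Q_{\lambda,H}&=\sum_{l,j}s_lt_j\,q_{lj}.
\end{align*}
Differentiation along $\fk$ shows that the critical set of $f_{lj}$ is $\{q_{lj}=0\}$. Let $Z=\omega_1+\dots+\omega_r$, and let $\Z$ be the vector field generating the flow $x\mapsto e^{\tau Z}x$. It is invariant under $A$.

\begin{lemma}\label{lem:positive}
One has $\Z f_{lj}\gtrsim q_{lj}$ on $\F$, for all $l$ and $j$.
\end{lemma}

\begin{proof}
Let $Y,Y'$ be dominant. They lie in a common closed Weyl chamber of a maximal abelian subspace of $\fp\oplus i\fk$, a space on which $U$ acts orthogonally for the Killing form. By Kostant's convexity theorem \cite{kostant}, $\ip{\Ad(g)Y,Y'}\le\ip{Y,Y'}$ for all $g\in U$. Take $g=e^{i\tau X}$ with $X\in\fp$. The $\fp$-component of $\Ad(g)Y$ is then $\cos(\tau\ad X)Y$, so that
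\[
\ip{|\ad X|Y,Y'}=\frac2\pi\int_0^\infty\big\langle(1-\cos(\tau\ad X))Y,Y'\big\rangle\,\frac{d\tau}{\tau^2}\ \ge\ 0 .
\]
Apply this with $X=x\omega_l$, $Y=Z-\omega_j$ and $Y'=\omega_j$. By \eqref{eq:flow},
\[
\Z f_{lj}(x)=\ip{|\ad X|Z,\omega_j}\ge\ip{|\ad X|\omega_j,\omega_j}\ge\|\ad\omega_l\|^{-1}q_{lj}(x).\qedhere
\]
\end{proof}

The following form of the stationary phase estimate makes no assumption on the Hessian.

\begin{lemma}\label{lem:ibp}
Let $\Psi$ be a smooth real function such that $E=\Z\Psi$ satisfies $E\ge0$ and $|\Z^mE|\le C_0E$ for $m\le J$. Let $a$ be smooth with compact support. Then
\[
\Big|\int e^{i\Psi}a\,dx\Big|\le C\int(1+E)^{-J}\max_{m\le J}|\Z^ma|\,dx,
\]
where $C$ depends only on $\Z$, $J$ and $C_0$. The same holds for a linear vector field $\Z$ on a Euclidean space.
\end{lemma}

\begin{proof}
The operator $(1+E)^{-1}(1-i\Z)$ reproduces $e^{i\Psi}$. Its transpose maps $a$ to $(1+i\Z+i\operatorname{div}\Z)\big((1+E)^{-1}a\big)$. Apply the transpose $J$ times, and use $|\Z^m(1+E)^{-1}|\le C(1+E)^{-1}$.
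\end{proof}

\section{Desingularization and analysis of the phase functions}

The closed chamber is the union of $r!$ sectors, according to the order of the $s_l$. After renumbering the simple roots it suffices to treat the sector
\begin{equation}\label{eq:sector}
s_1\ge s_2\ge\dots\ge s_r\ge0.
\end{equation}
It is the image of $[0,\infty)\times[0,1]^{r-1}$ under $s_l=\eta_1\cdots\eta_l$, which is a chart of the iterated blow-up of the coordinate subspaces. For $\alpha\in\Sigma^+$, let $\ell(\alpha)$ be the least $l$ with $\alpha(\omega_l)\ne0$. In this chart $\alpha(\lambda)$ is the monomial $s_{\ell(\alpha)}$ times a unit:
\begin{equation}\label{eq:monomial}
s_{\ell(\alpha)}\le\alpha(\lambda)\lesssim s_{\ell(\alpha)} .
\end{equation}

We next choose coordinates on $\F$ adapted to this chart. For $0\le b\le r$ put
\[
\fv_l=\bigoplus_{\ell(\alpha)=l}\fg_{-\alpha},\qquad \fn_b=\fv_1\oplus\dots\oplus\fv_b .
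\]
The components of $u\in\fn_b$ are written $u_l\in\fv_l$ and $u_\alpha\in\fg_{-\alpha}$. Let $P_b\supset P$ be the parabolic subgroup whose Levi subgroup $L_b$ is the centralizer of $\omega_1,\dots,\omega_b$. Then $\fn_b$ is the nilradical of the opposite parabolic subalgebra. Since $[\fv_l,\fv_{l'}]\subset\fv_{\min(l,l')}$, the group $\exp\fn_b$ is an iterated semidirect product. Thus
\[
\bar n(u)=\exp u_1\cdots\exp u_b
\]
defines a diffeomorphism of $\fn_b$ onto it, which carries Lebesgue measure to Haar measure. For $w\in W$, the map $u\mapsto w\bar n(u)P_b$ is a chart of $G/P_b$. We say that $x\in\F$ \emph{lies over $u$} in the chart $w$ if its image in $G/P_b$ is $w\bar n(u)P_b$. It then also lies over $(u_1,\dots,u_l)\in\fn_l$ for each $l\le b$. By the Bruhat decomposition and compactness, we can fix $R$ such that, for any $b$, every $x$ lies over some $u$ with $|u|<R$ in some chart.

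In the chart $w$, the element $e^H$ acts by
\begin{equation}\label{eq:linear}
u_\alpha\longmapsto e^{-\alpha(w^{-1}H)}u_\alpha ,
\end{equation}
so $\Z$ is a linear vector field tangent to each of the subspaces
\[
V_{lj}=\{u:\ u_\alpha=0\text{ whenever }\ell(\alpha)\le l\text{ and }\alpha(w^{-1}\omega_j)\ne0\}.
\]
The asymptotic parameters attached to the direction $u_\alpha$ are
\[
c_\alpha=\alpha(\lambda)\,|\alpha(w^{-1}H)|,\qquad \hat c_\alpha=\alpha(\lambda)\,|\alpha(w^{-1}\hat H)|.
\]
The product $\prod_{\alpha\in\Sigma^+}(1+c_\alpha)^{-m_\alpha/2}$ is the term of \eqref{eq:Omega} belonging to $w$. For $J>n/2$ and any fixed radius $R'$, rescaling the variables gives
\begin{equation}\label{eq:volume}
\int_{u\in\fn_b,\ |u|\le R'}\Big(1+\sum_{\ell(\alpha)\le b}c_\alpha|u_\alpha|^2\Big)^{-J}du\lesssim\prod_{\ell(\alpha)\le b}(1+c_\alpha)^{-m_\alpha/2}.
\end{equation}

\begin{lemma}\label{lem:chart}
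Let $x$ lie over a point $u$ in a fixed bounded subset of $\fn_b$, and let $l\le b$. Then
\begin{equation}\label{eq:dist}
q_{1j}(x)+\dots+q_{lj}(x)\asymp\dist(u,V_{lj})^2 .
\end{equation}
As a function of $u$, the difference $f_{lj}-f_{lj}(wM)$ vanishes to second order on $V_{lj}$. If $H$ is dominant and \eqref{eq:sector} holds, then
\begin{equation}\label{eq:Qlower}
Q_{\lambda,H}(x)\gtrsim\sum_{\ell(\alpha)\le b}c_\alpha|u_\alpha|^2 .
\end{equation}
\end{lemma}

\begin{proof}
We compute the squared length of the vector field induced by $\omega_j$ on $G/P_l$ in two ways. Let $x=kM$ and $Y'=\Ad(k^{-1})\omega_j$. For the natural $K$-invariant metric the squared length is $\sum_{\ell(\alpha)\le l}|Y'_{-\alpha}|^2$. This is comparable to $\sum_{l'\le l}|[\omega_{l'},Y']|^2$, which is the left side of \eqref{eq:dist}. In the chart, the vector field has the components $-\alpha(w^{-1}\omega_j)u_\alpha$, $\ell(\alpha)\le l$. This gives the right side.

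It follows that $df_{lj}=0$ on the connected set $V_{lj}$, which contains $0$. This is the second assertion. Finally, the integers $\alpha(w^{-1}\omega_j)$, $1\le j\le r$, are all non-negative or all non-positive. Hence
\[
Q_{\lambda,H}\ge s_l\sum_jt_j(q_{1j}+\dots+q_{lj})\gtrsim s_l\sum_{\ell(\alpha)=l}|\alpha(w^{-1}H)|\,|u_\alpha|^2,
\]
and \eqref{eq:Qlower} follows from \eqref{eq:monomial} by summing over $l\le b$.
\end{proof}

\begin{proposition}\label{prop:phase}
Let $\lambda$ and $H$ be dominant, and put $E_{\lambda,H}=\Z\Psi_{\lambda,H}$. For all $m\ge1$ one has
\begin{enumerate}
\item[(i)] $\Z\psi_{\lambda,H}\asymp Q_{\lambda,H}$ and $|\Z^m\psi_{\lambda,H}|\lesssim Q_{\lambda,H}$;
\item[(ii)] $E_{\lambda,H}\ge0$, $|\Z^mE_{\lambda,H}|\lesssim E_{\lambda,H}$ and $|\Z^m\delta_H|\lesssim\delta_H$;
\item[(iii)] $E_{\lambda,H}(x)\gtrsim Q_{\lambda,\hat H}(e^{\tau H}x)$ for all $x\in\F$ and $0\le\tau\le1$.
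\end{enumerate}
\end{proposition}

\begin{proof}
Since $\Z$ is tangent to $V_{1j}$, the function $\Z^mf_{1j}$ vanishes to second order there. By \eqref{eq:dist} it is $O(q_{1j})$ on $\F$. Any simple root can be numbered first, so $|\Z^mf_{lj}|\lesssim q_{lj}$ for all $l,j$. Together with Lemma \ref{lem:positive} and $s_lt_j\ge0$, this proves (i).

The first two claims of (ii) follow from (i), \eqref{eq:average} and the $A$-invariance of $\Z$. By \eqref{eq:cocycle},
\[
\Psi_{\rho,H}(e^{\tau Z}x)-\Psi_{\rho,H}(x)=\Psi_{\rho,\tau Z}(e^Hx)-\Psi_{\rho,\tau Z}(x).
\]
Thus $\Z\log\delta_H(x)=\psi_{\rho,Z}(x)-\psi_{\rho,Z}(e^Hx)$. This function and its $\Z$-derivatives are bounded uniformly in $H$, which gives the third claim.

For (iii), note that $q_{lj}(e^Yx)\asymp q_{lj}(x)$ for $Y$ in a bounded subset of $\fa$. This follows from \eqref{eq:linear} and the case $l=1$ of \eqref{eq:dist}, again after renumbering. Write $H$ as the sum of the dominant elements $\tau(H-\hat H)$, $\hat H$ and $(1-\tau)(H-\hat H)$, and let $y=e^{\tau(H-\hat H)}x$. By \eqref{eq:cocycle}, (ii), \eqref{eq:average} and (i),
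\[
E_{\lambda,H}(x)\ge E_{\lambda,\hat H}(y)\asymp Q_{\lambda,\hat H}(y)\asymp Q_{\lambda,\hat H}(e^{\tau\hat H}y)=Q_{\lambda,\hat H}(e^{\tau H}x).\qedhere
\]
\end{proof}

For large $H$ we have to follow the two points $x$ and $e^Hx$ at once. Fix $b$ and $w$, let $H$ be dominant, and put $Y=w^{-1}H$. We introduce a new variable $z\in\fn_b$ by
\begin{equation}\label{eq:z}
u^0_\alpha=\min(1,e^{\alpha(Y)})\,z_\alpha,\qquad u^1_\alpha=\min(1,e^{-\alpha(Y)})\,z_\alpha .
\end{equation}
If $x$ lies over $u^0$, then $e^Hx$ lies over $u^1$, and $|z_\alpha|=\max(|u_\alpha^0|,|u_\alpha^1|)$. Assume \eqref{eq:sector}. For $z$ in a bounded set, Proposition \ref{prop:phase}(iii) and \eqref{eq:Qlower} give
\begin{equation}\label{eq:Elower}
E_{\lambda,H}(x)\gtrsim\sum_{\ell(\alpha)\le b}\hat c_\alpha|z_\alpha|^2 .
\end{equation}

\begin{lemma}\label{lem:trap}
There is an $\eps_0>0$ with the following property. Suppose that \eqref{eq:sector} holds, that $s_l\ge1$ for $l\le b$, and that $x$ lies over $u^0\in\fn_b$ with $|u^0|\le R$. If $E_{\lambda,H}(x)\le\eps_0$, then $|u^1|<3R$.
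\end{lemma}

\begin{proof}
Let $e^{\tau H}x$ lie over $u(\tau)$, and suppose that $|u(\tau)|=3R$ for some $\tau\in[0,1]$. By Proposition \ref{prop:phase}(iii) and \eqref{eq:Qlower}, $\sum\hat c_\alpha|u_\alpha(\tau)|^2\le C\eps_0$. If $|\alpha(Y)|\ge1$, then $\hat c_\alpha\ge1$ by \eqref{eq:hat} and \eqref{eq:monomial}. For the other roots, $|u_\alpha(\tau)|\le e|u^0_\alpha|$. Hence $9R^2\le e^2R^2+C\eps_0$, which is false for small $\eps_0$. The claim follows by continuity.
\end{proof}

We now separate the base $G/P_b$ from the fiber. Let $L=L_b$, write $\lambda=\lambda'+\lambda''$ with $\lambda'=\sum_{l\le b}s_l\omega_l$, and define, for $u\in\fn_b$ and $k\in K_L$,
\[
S(u)=\ip{\lambda',\cH(\bar n(u))},\qquad v_u(k)=e^{\ip{i\lambda''-\rho,\cH(\bar n(u)k)}} .
\]
The points over $u^0$ are $x=w\bar n(u^0)kP$, and $e^Hw\bar n(u^0)k=w\bar n(u^1)e^Yk$. Since $\lambda'$ is orthogonal to $\Sigma_L$, equation \eqref{eq:hom} shows that at these points
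\begin{equation}\label{eq:S}
\Psi_{\lambda',H}(x)=\ip{\lambda',Y}+S(u^1)-S(u^0).
\end{equation}

\begin{lemma}\label{lem:fiber}
Let $h$ be a bounded measurable function on $\fn_b$, regarded as a function on $\F$ through the chart $w$. With a suitable normalization of $dz$,
\[
e^{\rho(H)}\int_\F h\,e^{i\Psi_{\lambda,H}}\delta_H\,dx=e^{i\ip{\lambda',Y}}\int_{\fn_b}h(u^0)\,e^{i(S(u^1)-S(u^0))}\,B_{\lambda''}(H;v_{u^1},v_{u^0})\,dz .
\]
\end{lemma}

\begin{proof}
The function $F(g)=h(gP)\,e^{\ip{i\lambda-\rho,\cH(e^Hg)}}\,e^{\ip{-i\lambda-\rho,\cH(g)}}$ satisfies $F(gp)=e^{-2\rho(\cH(p))}F(g)$ for $p\in P$. For such functions
\[
\int_KF(k)\,dk=\int_{\fn_b}\int_{K_L}F(w\bar n(u^0)k)\,dk\,du^0 ,
\]
see \cite{knapp}, Section V.6. We have $\cH(\bar n(u^1)e^Yk)=\cH(\bar n(u^1)\kappa(e^Yk))+\cH(e^Yk)$. Applying \eqref{eq:hom} to $\lambda'$ and to $\rho-\rho_L$, we find that the inner integral equals
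\[
h(u^0)\,e^{\ip{i\lambda'-\rho+\rho_L,Y}}\,e^{i(S(u^1)-S(u^0))}\,\big(\pi_{\lambda''}(e^{-Y})v_{u^1},v_{u^0}\big)_{L^2}.
\]
By \eqref{eq:z}, $e^{-\ip{\rho-\rho_L,Y}}du^0=\prod_{\ell(\alpha)\le b}e^{-m_\alpha|\alpha(Y)|/2}\,dz$. The formula follows, because $\rho(H)=\frac12\sum_{\alpha\in\Sigma^+}m_\alpha|\alpha(Y)|$.
\end{proof}

\begin{proposition}\label{prop:weight}
For dominant $\lambda,H$ and $J>n/2$,
\[
e^{\rho(H)}\int_\F(1+E_{\lambda,H})^{-J}\,\delta_H\,dx\lesssim(1+|H|)^{n_0}\,\Omega(\hat H,\lambda).
\]
In particular, for dominant $H$ and all $\lambda\in\fa$,
\begin{equation}\label{eq:crude}
|\Phi_\lambda(H)|\lesssim(1+|H|)^{n_0}\,\Omega(\hat H,\lambda).
\end{equation}
\end{proposition}

\begin{proof}
Assume \eqref{eq:sector}, and let $b$ be the number of indices with $s_l\ge1$. By Lemma \ref{lem:trap} and \eqref{eq:Elower}, every point with $E_{\lambda,H}\le\eps_0$ satisfies, in some chart $w$,
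\[
|z|\le4R,\qquad\sum_{\ell(\alpha)\le b}\hat c_\alpha|z_\alpha|^2\le C .
\]
Apply Lemma \ref{lem:fiber} with spectral parameter $0$ to the characteristic function of this set, and bound $B_0$ by Lemma \ref{lem:ode}. Since $\hat c_\alpha\lesssim1$ for $\ell(\alpha)>b$, we obtain
\[
e^{\rho(H)}\int_{E_{\lambda,H}\le\eps_0}\delta_H\,dx\lesssim(1+|H|)^{n_0}\,\Omega(\hat H,\lambda).
\]
Now $E_{\lambda,H}$ is linear in $\lambda$, and $\Omega(\hat H,2^{-m}\lambda)\le2^{mn/2}\Omega(\hat H,\lambda)$. The first assertion follows by applying the last bound to $2^{-m}\lambda$, multiplying by $2^{-mJ}$, and summing over $m\ge0$. The second follows from Lemma \ref{lem:ibp}, Proposition \ref{prop:phase}(ii) and $W$-invariance in $\lambda$.
\end{proof}

\section{Comparison with the constant term}

Estimate \eqref{eq:crude} already settles the case of bounded $H$. To remove the factor $(1+|H|)^{n_0}$ we compare $\Phi_\lambda$ with its constant term. The usual bounds for the difference contain a power of $|\lambda|$, which we have to avoid. We therefore treat the large coordinates of $\lambda$ by stationary phase, and use Lemma \ref{lem:ode} only for the remaining ones.

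Fix $j$ and a dominant $H$, and let $H_\tau$ be obtained from $H$ by replacing $t_j$ with $\tau$. The number $\hat\Omega=\Omega(\hat H_\tau,\lambda)$ is the same for all $\tau\ge1$.

\begin{proposition}\label{prop:approx}
There is an integer $d$, depending only on $G$, with the following property. Let $\lambda\in\fa$, $T\ge2$, and $t_l\le T$ for $l\ne j$. Then there is a $\gamma\in\E_d$ such that
\[
|\Phi_\lambda(H_\tau)-\gamma(\tau)|\lesssim T^{-1}\hat\Omega\qquad\text{for }T\le\tau\le4T,
\]
with an implied constant independent of $T$.
\end{proposition}

\begin{proof}
We may assume \eqref{eq:sector}. Let $b$ be the number of indices with $s_l\ge T$, so that $|\lambda''|\lesssim T$. The variables $\tau,\tau'$ will range over $[T/2,5T]$, so that $|H_\tau|\lesssim T$. The letters $C,c$ denote positive constants depending only on $G$.

\emph{Step 1. Localization.} Choose a smooth partition of unity $(\chi_w)$ on $G/P_b$ such that $\chi_w$ is supported in the ball $|u|<R$ of the chart $w$. Let $\tilde\chi_w$ have compact support in that chart and be equal to $1$ for $|u|\le3R$. We regard both as functions on $\F$. By Lemma \ref{lem:trap}, applied to $\lambda/T$, the amplitude
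\[
\chi_w(x)\big(1-\tilde\chi_w(e^{H_\tau}x)\big)\delta_{H_\tau}(x)
\]
is supported where $E_{\lambda,H_\tau}\ge\eps_0T$. Its $\Z$-derivatives are $O(\delta_{H_\tau})$. By Lemma \ref{lem:ibp} with large $J$ and Proposition \ref{prop:weight}, it contributes $O(T^{-1}\hat\Omega)$ to $\Phi_\lambda(H_\tau)$. Lemma \ref{lem:fiber} therefore gives
\begin{equation}\label{eq:pieces}
\Phi_\lambda(H_\tau)=\sum_{w\in W}e^{i\ip{w\lambda',H_\tau}}F_w(\tau,\tau)+O(T^{-1}\hat\Omega),
\end{equation}
where
\[
F_w(\tau',\tau)=\int e^{i(S(u^1)-S(u^0))}\chi_w(u^0)\,\tilde\chi_w(u^1)\,B_{\lambda''}(H_\tau;v_{u^1},v_{u^0})\,dz ,
\]
and $u^0,u^1$ are defined by \eqref{eq:z} with $Y=w^{-1}H_{\tau'}$.

Fix $w$, and put $q(z)=\sum_{\ell(\alpha)\le b}\hat c_\alpha|z_\alpha|^2$. By \eqref{eq:S}, the $\Z$-derivative of the phase of $F_w$ is $E_{\lambda',H_{\tau'}}$. This is $\gtrsim q(z)$ for bounded $z$ by \eqref{eq:Elower}, since $\alpha(\lambda')\asymp\alpha(\lambda)$ for $\ell(\alpha)\le b$. For the other roots $\hat c_\alpha\lesssim T$. Hence Lemma \ref{lem:ibp} with $J=n+2$, Proposition \ref{prop:phase}(ii) and \eqref{eq:volume} show that
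\begin{equation}\label{eq:base}
\Big|\int e^{i(S(u^1)-S(u^0))}a(z)\,dz\Big|\lesssim T^{n/2}\,\hat\Omega\ \max_{m\le n+2}\ \sup_z\frac{|\Z^ma(z)|}{1+q(z)}
\end{equation}
for every smooth $a$ supported in a fixed ball. Note also that, for bounded $u$, the derivatives of order $m$ of $v_u(k)$ in $(u,k)$ are $O(T^m)$.

\emph{Step 2. Dependence on $\tau'$.} Put $Y_0=w^{-1}\omega_j$, and let $\iota\in\{0,1\}$. The derivative $\partial_{\tau'}u^\iota_\alpha$ is either $0$ or $-|\alpha(Y_0)|e^{-|\alpha(Y)|}z_\alpha$. If $\alpha(Y_0)\ne0$, then $|\alpha(Y)|\ge\tau'\ge T/2$. By Lemma \ref{lem:ode}, the $\tau'$-derivative of the amplitude of $F_w$ is therefore $O(T^Ce^{-T/2})$ in $C^{n+2}$.

To differentiate the phase, write $S=\sum_{l\le b}s_lS_l$ with $S_l(u)=\ip{\omega_l,\cH(\bar n(u))}$. By \eqref{eq:hom}, $S_l$ depends only on $u_1,\dots,u_l$. From \eqref{eq:S} and \eqref{eq:flow} we get
\[
f_{lj}-f_{lj}(wM)=-\sum_{\ell(\alpha)\le l}\alpha(Y_0)\,u_\alpha\cdot\partial_{u_\alpha}S_l .
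\]
The left side vanishes to second order on $V_{lj}$ by Lemma \ref{lem:chart}. Hence $\partial_{u_\alpha}S_l=0$ on $V_{lj}$ whenever $\alpha(Y_0)\ne0$. It follows that
\[
e^{T/2}\,\partial_{\tau'}S_l(u^\iota)=e^{T/2}\sum_{\ell(\alpha)\le l}\partial_{\tau'}u^\iota_\alpha\cdot(\partial_{u_\alpha}S_l)(u^\iota)
\]
is a function of $z$ that vanishes to second order on $V_{lj}$ and has uniformly bounded derivatives on bounded sets. This function and its $\Z$-derivatives are thus $O(\dist(z,V_{lj})^2)$. Moreover $s_l\dist(z,V_{lj})^2\le q(z)$, because $\hat c_\alpha\ge s_l$ when $\ell(\alpha)\le l$ and $\alpha(Y_0)\neq0$. We can now apply \eqref{eq:base} to $\partial_{\tau'}F_w$. Integrating in $\tau'$, we obtain
\begin{equation}\label{eq:freeze}
|F_w(\tau,\tau)-F_w(T,\tau)|\lesssim T^Ce^{-T/2}\,\hat\Omega .
\end{equation}

\emph{Step 3. Dependence on $\tau$.} Let $F(\tau)=F_w(T,\tau)$ and $\cP=\cP_{\lambda''}$. By Lemma \ref{lem:ode} and \eqref{eq:base}, on $[T/2,5T]$ we have
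\[
|\partial_\tau^mF|\lesssim T^C\hat\Omega\quad(m\le m_0),\qquad|\cP(\partial_\tau)F|\lesssim T^Ce^{-T/2}\,\hat\Omega .
\]
Suppose that a function $y$ satisfies $|y|\le A_1$ and $|y'-\zeta y|\le A_2$ on an interval $I$, where $\operatorname{Re}\zeta\ne0$. Integrating from the appropriate endpoint gives
\[
|y(\tau)|\le A_2/|\operatorname{Re}\zeta|+A_1e^{-|\operatorname{Re}\zeta|\dist(\tau,\partial I)} .
\]
The zeros of $\cP$ are $O(T)$, and their real parts lie in a fixed finite set. We may therefore remove the zeros off the imaginary axis one at a time, shortening the interval by $T/(2m_0)$ at both ends each time. The remaining monic factor $\cP_{\rm im}$ has only imaginary zeros, and
\[
|\cP_{\rm im}(\partial_\tau)F|\lesssim e^{-cT}\hat\Omega\qquad\text{on }[T,4T].
\]
For real $\xi$, the operator $\partial_\tau-i\xi$ has a right inverse of norm at most $3T$ on $C([T,4T])$. Consequently $F$ differs by $O(T^{m_0}e^{-cT}\hat\Omega)$ from an exact solution of $\cP_{\rm im}(\partial_\tau)y=0$. Such a solution lies in $\E_{m_0}$ if the zeros are simple, and in general it is a uniform limit on $[T,4T]$ of elements of $\E_{m_0}$. In view of \eqref{eq:pieces} and \eqref{eq:freeze}, the proposition holds with $d=m_0|W|$.
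\end{proof}

\begin{proposition}\label{prop:ct}
Let $\lambda\in\fa$ be regular and $H\in\fa^+$, and suppose that $t_j=\max_lt_l\ge2$. Then, uniformly in $\lambda$ and $H$,
\[
|\Phi_\lambda(H)-\Phi^j_\lambda(H)|\lesssim t_j^{-1}\,\Omega(\hat H,\lambda).
\]
\end{proposition}

\begin{proof}
For $m\ge0$, let $\gamma_m$ be given by Proposition \ref{prop:approx} with $T=T_m=2^mt_j$. The function $\gamma_{m+1}-\gamma_m\in\E_{2d}$ is $O(T_m^{-1}\hat\Omega)$ on $[2T_m,4T_m]$. By Theorem \ref{thm:turan} the same bound holds on $[0,4T_m]$, and in particular at $\tau=t_j$. Summation gives
\[
|\Phi_\lambda(H)-\gamma_m(t_j)|\lesssim t_j^{-1}\hat\Omega\qquad\text{for all }m.
\]
On the other hand, $\tau\mapsto\gamma_m(\tau)-\Phi^j_\lambda(H_\tau)$ belongs to $\E_{d+|W|}$. By Theorem \ref{thm:HC}(ii), its supremum on $[T_m,4T_m]$ tends to $0$ as $m\to\infty$, with $\lambda$ and $H$ fixed. A second application of Theorem \ref{thm:turan} shows that $\gamma_m(t_j)\to\Phi^j_\lambda(H)$.
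\end{proof}

\section{Proofs of the main theorems}

We treat the three types of symmetric spaces in turn, beginning with the flat case.

\begin{theorem}\label{thm:flat}
For every integer $J>n/2$ there are constants $c,C>0$ such that for all $H,\lambda\in\fa$
\[
c\,\Omega(H,\lambda)\le\sup_{\|a\|_{C^J(K)}\le1}|I(H,\lambda;a)|\le C\,\Omega(H,\lambda).
\]
\end{theorem}

\begin{proof}
After translating $a$ on both sides by elements of $W$ and averaging it over $M$, we may assume that $H$ is dominant, that \eqref{eq:sector} holds, and that $a$ is a function on $\F$. By Lemma \ref{lem:ibp} and Proposition \ref{prop:phase}(i),
\[
|I(H,\lambda;a)|\lesssim\|a\|_{C^J}\int_\F(1+Q_{\lambda,H})^{-J}dx .
\]
The upper bound follows from \eqref{eq:Qlower} and \eqref{eq:volume} with $b=r$.

Suppose that the quotient of the supremum by $\Omega$ tends to $0$ along a sequence of dominant pairs $(H,\lambda)$. We may assume that \eqref{eq:sector} holds throughout, and that the largest term of $\Omega$ belongs to a fixed $w$. By Lemma \ref{lem:chart} and Taylor's formula, in the chart $w$
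\[
\psi_{\lambda,H}-\ip{w\lambda,H}=\sum_{l,j}s_lt_j\sum_{\alpha,\beta}g^{lj}_{\alpha\beta}(u)(u_\alpha,u_\beta).
\]
Here the $g^{lj}_{\alpha\beta}(u)$ are bilinear forms depending smoothly on $u$ and not on the parameters. The inner sum runs over the roots that occur in the equations of $V_{lj}$, for which $c_\alpha,c_\beta\ge s_lt_j$.

Substitute $u_\alpha=\eps_\alpha y_\alpha$ with $\eps_\alpha=(1+c_\alpha)^{-1/2}$. The Jacobian is comparable to $\Omega(H,\lambda)$. Pass to a subsequence along which all the bounded quantities $\eps_\alpha$ and $s_lt_j\eps_\alpha\eps_\beta$ converge. Write $y=(y',y'')$, where $y'$ collects the components with $\eps_\alpha\to0$. The displayed phase then converges locally in $C^\infty$ to a function $\psi_\infty$ that is a polynomial of degree at most two in $y'$. The quadratic form $\psi_\infty(y',0)$ is non-degenerate, because $\Z\psi_\infty(y',0)\gtrsim|y'|^2$ by \eqref{eq:Qlower}.

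Take a fixed $a\ge0$ with small support around $u=0$ and $a(0)>0$. By Lemma \ref{lem:ibp}, inserting the factor $e^{-\eps|y'|^2}$ changes the integral over $y$ by
\[
O\Big(\int(1+|y|^2)^{-J}\min(1,\eps|y'|^2)\,dy\Big),
\]
which tends to $0$ with $\eps$, uniformly along the sequence. The integrals over $y$ therefore converge to $\int a_\infty(y'')\Gamma(y'')\,dy''$. Here $a_\infty\ge0$ has small support and $a_\infty(0)>0$, while $\Gamma(y'')$ is the Fresnel integral $\int e^{i\psi_\infty}dy'$. Since $\Gamma$ is continuous near $0$ and $\Gamma(0)\neq0$, the limit is non-zero if the support of $a$ is small enough. This is a contradiction.
\end{proof}

For the compact case we recall the Cartan--Helgason theorem; see \cite{helgason}, Chapter V, Section 4. The highest weights of the $K$-spherical representations of $U$ are the sums $\mu=\sum_ln_l\mu_l$ with integers $n_l\ge0$, where $\mu_l$ is a certain positive multiple of $\omega_l$. Let $\pi_l$ be the representation of $G_\C$ with highest weight $\mu_l$, and $e_l$ a unit highest weight vector. For $g\in G$, the function $e^{\ip{\mu_l,\cH(g)}}=\|\pi_l(g)e_l\|$ is a constant multiple of the inner product of $\pi_l(g)e_l$ with the $K$-fixed vector. It thus extends to a holomorphic function $\Delta_l$ on $G_\C$, and
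\begin{equation}\label{eq:compact}
\phi_\mu(g)=\int_K\prod_l\Delta_l(gk)^{n_l}\,dk .
\end{equation}

\begin{theorem}\label{thm:compact}
There is a constant $C$ such that for all spherical highest weights $\mu$ and all $H\in\fa$
\[
|\phi_\mu(e^{iH})|\le C\sum_{w\in W}\ \prod_{\alpha\in\Sigma^+}\big(1+|\sin\alpha(H)|\,|\alpha(w\mu)|\big)^{-m_\alpha/2}.
\]
\end{theorem}

\begin{proof}
Both sides are periodic and $W$-invariant in $H$. By compactness it suffices to consider $H=H_0+Y$, where $H_0$ is fixed and $Y$ is small and dominant. The constants may depend on $H_0$. We assume \eqref{eq:sector} for $\lambda=\mu$, and note that $n_l\asymp s_l$.

Fix $l$. For $x=kM$, let $p_\beta(x)$ be the squared norm of the component of $\pi_l(k)e_l$ of restricted weight $\beta$. Then $\sum_\beta p_\beta=1$, and $\Delta_l(e^Xk)^2=\sum_\beta p_\beta(x)e^{2\beta(X)}$ for $X\in\fa$, hence for $X\in\fa_\C$. By \eqref{eq:flow} it follows that $\sum_\beta p_\beta\,\beta(Y)=\psi_{\mu_l,Y}$. Since
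\[
p_\beta(e^{\tau Z}x)=p_\beta(x)\,e^{2\tau\beta(Z)}\Delta_l(e^{\tau Z}k)^{-2},
\]
we also have $|\Z^mp_\beta|\lesssim p_\beta$. Put
\[
a_l(x)=\Delta_l(e^{iH}k)\,e^{-i\psi_{\mu_l,Y}(x)},\qquad D_l=\sum_{\beta,\beta'}p_\beta\,p_{\beta'}\sin^2\big((\beta-\beta')(H)\big).
\]
Then $|a_l|^4=1-2D_l$, so that $|a_l|\le e^{-D_l/2}$. We claim that
\begin{equation}\label{eq:al}
|\Z^ma_l|\lesssim D_l\qquad\text{for }m\ge1 .
\end{equation}

To prove this at a point $x$, choose $\beta_0$ with $p_{\beta_0}(x)$ maximal. Write $\eta_\beta=(\beta-\beta_0)(Y)$ and $e^{2i(\beta-\beta_0)(H)}=1+2i\eta_\beta+\vartheta_\beta$. Distinguishing whether or not $(\beta-\beta_0)(H_0)\in\pi\mathbb Z$, we see that for small $Y$
\[
\eta_\beta^2+|\vartheta_\beta|\lesssim\sin^2\big((\beta-\beta_0)(H)\big).
\]
With $\eta=\sum p_\beta\eta_\beta$ and $\vartheta=\sum p_\beta\vartheta_\beta$ we have
\[
a_l^2=e^{2i\beta_0(H_0)}e^{-2i\eta}(1+2i\eta+\vartheta).
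\]
At $x$, all $\Z^m\eta$ with $m\ge0$ are $O(D_l^{1/2})$, and all $\Z^m\vartheta$ are $O(D_l)$. The function $e^{-2i\eta}(1+2i\eta)-1$ has a double zero at $\eta=0$, so \eqref{eq:al} holds for $a_l^2$. Where $D_l\le1/4$ we may take the square root, and elsewhere \eqref{eq:al} is trivial. This proves the claim.

It follows that
\[
|\Z^m(a_l^{n_l})|\lesssim(1+n_lD_l)^me^{-n_lD_l/2}\lesssim e^{-n_lD_l/4}.
\]
We apply Lemma \ref{lem:ibp} to \eqref{eq:compact}, with phase $\psi_{\mu,Y}$ and amplitude $\prod_l a_l^{n_l}$, and obtain
\begin{equation}\label{eq:compact2}
|\phi_\mu(e^{iH})|\lesssim\int_\F\Big(1+Q_{\mu,Y}+\sum_ls_lD_l\Big)^{-J}dx .
\end{equation}

It remains to bound the $D_l$ from below in a chart $w$. The quantity $2D_l$ is the squared sine of the angle between the complex lines through $\pi_l(k)e_l$ and $\pi_l(e^{2iH}k)e_l$. The common stabilizer of the lines $\C e_1,\dots,\C e_l$ in $G_\C$ is the complex parabolic subgroup belonging to $P_l$. Therefore $u\mapsto(\C\,\pi_{l'}(w\bar n(u))e_{l'})_{l'\le l}$ is an injective immersion of $\fn_l\otimes\C$ into a product of projective spaces, and it is bi-Lipschitz on compact sets. In these coordinates $e^{2iH}$ multiplies $u_\alpha$ by $e^{-2i\alpha(w^{-1}H)}$. For bounded $u$ we thus get
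\[
D_1+\dots+D_l\gtrsim\sum_{\ell(\alpha)\le l}\sin^2\big(\alpha(w^{-1}H)\big)\,|u_\alpha|^2 .
\]
Finally, every root $\alpha$ satisfies $|\sin\alpha(H)|\lesssim\sin^2\alpha(H)+|\alpha(Y)|$ for small $Y$. Together with \eqref{eq:monomial} and \eqref{eq:Qlower}, this gives
\[
Q_{\mu,Y}+\sum_ls_lD_l\gtrsim\sum_{\alpha\in\Sigma^+}\alpha(\mu)\,|\sin\alpha(w^{-1}H)|\,|u_\alpha|^2 .
\]
The theorem follows from \eqref{eq:compact2} and the rescaling used in \eqref{eq:volume}.
\end{proof}

It remains to prove the estimate on $G/K$ announced in the introduction.

\begin{theorem}\label{thm:main}
Let $G$ be a connected real semisimple Lie group with finite center, and let $\Theta$ be defined by \eqref{eq:Theta}. There is a constant $C$, depending only on $G$, such that
\[
|\varphi_\lambda(e^H)|\le C\,e^{-\rho(H)}\,\Theta(H,\lambda)
\]
for all $\lambda\in\fa$ and all dominant $H$.
\end{theorem}

\begin{proof}
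We use induction on the rank $r$, the case $r=0$ being trivial. The assertion is not affected by rescaling the inner product on the simple factors, so the induction hypothesis applies to $\varphi^L_\lambda$ for every proper Levi subgroup $L$. By continuity we may assume $H\in\fa^+$. Put $T=t_j=\max_lt_l$ and
\[
C_H=\sup_{\lambda\in\fa}\frac{|\Phi_\lambda(H)|}{\Theta(H,\lambda)} .
\]
By \eqref{eq:crude} and \eqref{eq:hat}, $C_H$ is finite, and it is bounded for $T\le2$. We have to bound it for $T\ge2$.

Let $0<\eps<1$, and suppose first that
\begin{equation}\label{eq:good}
|\alpha(\lambda)|\ge\eps/T\qquad\text{for all }\alpha\in\Sigma .
\end{equation}
Let $L$ be the centralizer of $\omega_j$, and denote the factors in \eqref{eq:Theta} by $\theta_\alpha(H,w\lambda)$. If $\alpha\in\Sigma_0^+\setminus\Sigma_L$, then $\alpha(H)\ge T$. The corresponding factor of \eqref{eq:c} at $w\lambda$ is therefore at most $\eps^{-1}\theta_\alpha(H,w\lambda)$. Insert the induction hypothesis into \eqref{eq:ct}. Since $c^L$ is $W_L$-invariant, we get
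\[
|\Phi_\lambda^j(H)|\lesssim\sum_{w\in W}|c^L(w\lambda)|\prod_{\alpha\in\Sigma_0^+\cap\Sigma_L}\theta_\alpha(H,w\lambda)\lesssim\eps^{-n}\,\Theta(H,\lambda).
\]
By Proposition \ref{prop:ct} and \eqref{eq:hat}, the same bound holds for $\Phi_\lambda(H)$.

We pass to arbitrary $\lambda$ by Bernstein's inequality. Using $\min(t,1/s)\asymp t/(1+ts)$ and $\alpha(H)\lesssim T$, one checks factor by factor that
\begin{equation}\label{eq:moderate}
\Theta(H,\lambda+\eta)\lesssim(1+T|\eta|)^{2n}\,\Theta(H,\lambda),\qquad\eta\in\fa .
\end{equation}
By \eqref{eq:average}, $|\cH(e^Hk)|\le|H|\lesssim T$. Hence $\lambda\mapsto\Phi_\lambda(H)$ is the Fourier transform of a finite measure supported in a ball of radius $O(T)$. It is reproduced by convolution with $T^r\chi(T\,\cdot)$ for a fixed Schwartz function $\chi$, so that \eqref{eq:moderate} gives
\[
|\nabla_\lambda\Phi_\lambda(H)|\lesssim T\,C_H\,\Theta(H,\lambda).
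\]
For any $\lambda$, each root excludes an interval of length at most $2\eps/T$ from the set of $\tau$ for which $\lambda+\tau Z$ satisfies \eqref{eq:good}. So $\lambda$ is at distance $O(\eps/T)$ from a point satisfying \eqref{eq:good}. By the mean value theorem and \eqref{eq:moderate},
\[
C_H\le C'\eps^{-n}+C'\eps\,C_H ,
\]
where $C'\ge1$ depends only on $G$. Since $C_H$ is finite, the choice $\eps=1/(2C')$ completes the proof.
\end{proof}

\begin{remark}
Spherical functions have zeros, so Theorems \ref{thm:compact} and \ref{thm:main} admit no pointwise converse. The majorant $\Theta$ does have the known order of magnitude in each of the classical regimes. At $\lambda=0$ it is a multiple of $\prod_{\alpha\in\Sigma_0^+}(1+\alpha(H))$, as in the two-sided estimate of \cite{anker}. For regular $\lambda$, its limit as all $\alpha(H)\to\infty$ is comparable to $|c(\lambda)|$. For fixed $H$ and $\lambda\to\infty$ along a ray, its terms have the orders of the contributions of the critical manifolds computed in \cite{dkv}.
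\end{remark}

\end{document}
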